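\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\gr}{\mathsf{gr}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}
\title[Log-concavity for the classical groups]{Log-concavity of tensor products for the symplectic and orthogonal groups and related degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $V_\lambda\otimes V_\mu$ embeds in $V_\nu\otimes V_\nu$ whenever $\lambda,\mu,\nu$ are dominant weights of a symplectic or spin group with $\lambda+\mu=2\nu$. This is Okounkov's log-concavity conjecture in types $B$, $C$ and $D$. We degenerate the product of two flag varieties to a tangent bundle, and control the degeneration by minors attached to one half of a triangular array.
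\end{abstract}

\subjclass[2020]{20G05, 05E10, 14M15}
\keywords{Classical groups, Tensor products, Log-concavity, Minors, Degenerations}
\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\CC$, and let $V_\lambda$ be its irreducible representation of highest weight $\lambda$. For finite dimensional representations, write $U\leq U'$ if $U$ is isomorphic to a subrepresentation of $U'$. Okounkov \cite{Ok97,Ok03} proposed that $V_\lambda$ depends on $\lambda$ in a log-concave way:
\begin{equation}\label{ok}
V_\lambda\otimes V_\mu\ \leq\ V_\nu\otimes V_\nu\qquad\text{whenever }\lambda+\mu=2\nu .
\end{equation}
For $GL_n$ this was proved by Lam, Postnikov and Pylyavskyy \cite{LPP07}.

In this paper, we prove \eqref{ok} for $Sp_{2n}$ and $Spin_m$, in every rank and for all dominant weights. With \cite{LPP07}, this settles it for all the classical groups. More generally, we show that
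\begin{equation}\label{main}
V_\lambda\otimes V_\mu\ \leq\ V_{\lambda'}\otimes V_{\mu'}
\end{equation}
if $\lambda'+\mu'=\lambda+\mu$ and $\lambda'$ lies on the segment from $\lambda$ to $\mu$ (Theorems \ref{thmC} and \ref{thmBD}). For $Sp_{2n}$, it is enough that $\lambda'$ is obtained by rounding a point of this segment. As a consequence, \eqref{ok} extends to any number of factors for this group.

Our use of minors resembles that in Kim's study of the symplectic nullcone \cite{Ki10}. There, a weight on products of minors degenerates a coordinate ring to a Hibi algebra, and the symplectic group is accounted for by keeping one half of a Gelfand-Tsetlin array. We filter the multi-homogeneous coordinate ring of $G/B\times G/B$ by the order of vanishing along the diagonal. Exchanging the two factors changes a leading form only by a sign. Hence the square of a leading form of degree $(\lambda,\mu)$ is a leading form of degree $(2\nu,2\nu)$, and \eqref{ok} follows if we can extract its square root. In a Hibi algebra this would be automatic by normality. We show that a single family of minors, covering the half array at a low enough cost, is already sufficient.

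\medskip

Chari, Fourier and Sagaki \cite{CFS14} conjectured \eqref{main}, for every simple group, whenever $\lambda'+\mu'=\lambda+\mu$ and $|\langle\lambda'-\mu',\alpha^\vee\rangle|\leq|\langle\lambda-\mu,\alpha^\vee\rangle|$ for all roots $\alpha$. They proved the resulting inequality of dimensions, and the conjecture itself for $SL_3$ and for $\lambda+\mu$ a multiple of a minuscule weight. Speyer \cite{Sp26} has settled type $A$. Outside type $A$, the earlier results known to us concern rank two \cite{BK22} or special families of weights. Okounkov's stronger conjecture, on the log-concavity of individual Littlewood-Richardson coefficients, is false \cite{CDW07}.

The filtration along the diagonal goes back to Wahl and Kumar \cite{Wa91,Ku92}. It is dual to the fusion product \cite{FL99}, which has been proposed as a route to \eqref{main} (e.g., \cite{Fo15}). Anticanonical divisors of maximal multiplicity along the diagonal were introduced in \cite{LMP98} for Frobenius splitting. They were constructed from minors in \cite{LT11} for $SL_n$ and in \cite{Th13} for $Sp_{2n}$. Our symplectic minors are of the same kind, and their initial monomials occur in \cite{FFL11}. The lifting argument is a standard use of Kawamata-Viehweg vanishing (see \cite[\S 9.5]{La04}). What we add is its combination with the exchange of factors, and a construction for the orthogonal groups, where minors have to be supplemented by quadrics.

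\medskip

The paper is organized in the following way. Section \ref{XX} sets up the filtration and finds minors and quadrics among the leading forms. Section \ref{deg} reduces \eqref{main} to the existence of what we call a cover. Covers are constructed for $Sp_{2n}$ in Section \ref{Sp} and for $Spin_m$ in Section \ref{SO}.

\section{Product of flag varieties: $X\times X$}\label{XX}

In this section, we fix our matrix conventions and attach spaces of polynomials to a tensor product.

\subsection{Matrices}
Let $G$ be $Sp_m$ with $m=2n\geq4$, or $Spin_m$ with $m\geq5$ and $n=\lfloor m/2\rfloor$. Put $\bar a=m+1-a$. We take a basis $e_1,\dots,e_m$ of $\CC^m$ in which the invariant form has $\langle e_a,e_b\rangle=0$ for $b\neq\bar a$ and $\langle e_a,e_{\bar a}\rangle=\pm1$. The sign is always $+$ in the orthogonal case. Set $l=n$ for $Sp_{2n}$ and $l=\lfloor(m-1)/2\rfloor$ for $Spin_m$.

The flag variety $X=G/B$ consists of the isotropic flags $F_1\subset\dots\subset F_l$ with $\dim F_i=i$. Its base point $o$ has $F_i=\langle e_1,\dots,e_i\rangle$. Let $N=\dim X$. We identify $T_oX$ with the space of strictly lower triangular matrices $\xi=(\xi_{ba})$ in the Lie algebra of $G$. They satisfy $\xi_{ba}=\pm\xi_{\bar a\bar b}$, and $\xi_{\bar aa}=0$ in the orthogonal case. So the coordinates on $T_oX$ are indexed by the \textit{half array}
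\begin{equation*}
\Gamma=\begin{cases}\{(b,a):1\leq a<b,\ a+b\leq m+1\}&\text{for }Sp_m,\\
\{(b,a):1\leq a<b,\ a+b\leq m\}&\text{for }Spin_m.\end{cases}
\end{equation*}
We write $[I:J]$ for the minor of $\xi$ with rows $I$ and columns $J$.

Weights are written in the usual coordinates $\epsilon_1,\dots,\epsilon_n$, and $\rho$ is half the sum of the positive roots. A rational weight is \textit{strictly dominant} if it is positive on every simple coroot. For a dominant weight $\lambda$, let $L_\lambda$ be the line bundle with $H^0(X,L_\lambda)=V_\lambda^*$. It is very ample if $\lambda$ is strictly dominant, and $-K_X=L_{2\rho}$. The Pl\"ucker coordinates of $F_i$ are sections of $L_{\varpi_i}$, where $\varpi_i=\epsilon_1+\dots+\epsilon_i$.

\subsection{Leading forms}
Let $Z=X\times X$, and let $\mathcal I$ be the ideal sheaf of its diagonal $\Delta$. The spaces
\begin{equation*}
\mathsf F^d(\lambda,\mu)=H^0\big(Z,\ \mathcal I^d\otimes(L_\lambda\boxtimes L_\mu)\big)
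\end{equation*}
form a finite decreasing filtration of $V_\lambda^*\otimes V_\mu^*$ by $G$-submodules. Since $\mathcal I^d/\mathcal I^{d+1}=S^d\Omega_X$, its quotients are $G$-submodules
\begin{equation*}
\gr^d(\lambda,\mu)\subset H^0(X,S^d\Omega_X\otimes L_{\lambda+\mu}).
\end{equation*}
The image of $s\in\mathsf F^d(\lambda,\mu)$ is called its \textit{leading form}. Note that the ambient space depends only on $d$ and $\lambda+\mu$.

\begin{lemma}\label{swap}
i) As $G$-modules, $V_\lambda^*\otimes V_\mu^*\cong\bigoplus_d\gr^d(\lambda,\mu)$.

ii) If $s\in\mathsf F^d(\lambda,\mu)$ has leading form $\sigma$, then the section $s'(x,y)=s(y,x)$ belongs to $\mathsf F^d(\mu,\lambda)$ and has leading form $(-1)^d\sigma$.
\end{lemma}

\begin{proof}
The first statement is complete reducibility. The exchange of factors fixes $\Delta$ pointwise and acts by $-1$ on its conormal bundle, which gives the second.
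\end{proof}

Let $P_d(\lambda,\mu)$ be the space of values at $o$ of the elements of $\gr^d(\lambda,\mu)$. It consists of the polynomials $p$ of degree $d$ on $T_oX$ such that, in a local trivialization,
\begin{equation*}
s(\exp(z\xi)o,\,o)=z^dp(\xi)+O(z^{d+1})\quad\text{for some }s\in\mathsf F^d(\lambda,\mu).
\end{equation*}
By Lemma \ref{swap}, $P_d(\lambda,\mu)=P_d(\mu,\lambda)$, and we may equally move the second point. We stress that $s$ has to vanish to order $d$ along all of $\Delta$.

\subsection{Minors and quadrics}

\begin{lemma}\label{forms}
i) $P_1(\rho,\rho)$ contains all linear forms.

ii) Let $1\leq i\leq j\leq l$. If $J\subset\{1,\dots,i\}$ and $I\subset\{j+1,\dots,m\}$ both have $d$ elements, then $[I:J]\in P_d(\varpi_i,\varpi_j)$.

iii) For $Spin_m$ and $1\leq a\leq l$, the quadric
\begin{equation*}
q_a(\xi)=\langle\xi e_a,\xi e_a\rangle=\sum_{a<b<\bar a}\xi_{ba}\xi_{\bar ba}
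\end{equation*}
belongs to $P_2(\varpi_a,\varpi_a)$.
\end{lemma}

\begin{proof}
i) Take $f,g\in H^0(X,L_\rho)$ with $f(o)=0\neq g(o)$. The leading form of $f\otimes g-g\otimes f$ at $o$ is $g(o)\,df_o$. The differentials $df_o$ span the cotangent space because $L_\rho$ is very ample.

ii) Let $u_1,\dots,u_i$ be a basis of $F_i$, and let $w$ span $\bigwedge^jF_j'$. Write $u_S$ for the wedge product of the $u_p$ with $p\in S$. With the shuffle signs, the tensor
\begin{equation*}
\sum_{|S|=d}\pm\, u_{S^c}\otimes(u_S\wedge w)
\end{equation*}
is bilinear in $u_1\wedge\dots\wedge u_i$ and $w$. So its coordinates are sections of $L_{\varpi_i}\boxtimes L_{\varpi_j}$. Modulo $F'_j$, each $u_p$ vanishes along $\Delta$. Hence these sections vanish to order $d$ along $\Delta$. Now take $u_p=\exp(z\xi)e_p$ and $w=e_1\wedge\dots\wedge e_j$. The coefficient of $e_{\{1,\dots,i\}\setminus J}\otimes(e_I\wedge w)$ is $\pm z^d[I:J]+O(z^{d+1})$.

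iii) Let $u_1,\dots,u_a$ and $w_1,\dots,w_a$ be bases of $F_a$ and $F_a'$. Let $\ell$ be the coefficient of $e_1\wedge\dots\wedge e_{a-1}$ on $\bigwedge^{a-1}\CC^m$. Write $u_{\hat p}$ for the wedge product with $u_p$ omitted. Then
\begin{equation*}
s=\sum_{p,r}(-1)^{p+r}\langle u_p,w_r\rangle\,\ell(u_{\hat p})\,\ell(w_{\hat r})
\end{equation*}
is bilinear in the two full wedge products, so it is a section of $L_{\varpi_a}\boxtimes L_{\varpi_a}$.

Take any $F$, any $\zeta\in\mathfrak{so}_m$, and $w_r=\exp(z\zeta)u_r$. Since $F_a$ is isotropic, $s$ vanishes at $z=0$, and its linear term in $z$ is
\begin{equation*}
\sum_{p,r}(-1)^{p+r}\langle u_p,\zeta u_r\rangle\,\ell(u_{\hat p})\,\ell(u_{\hat r}).
\end{equation*}
This is zero, as $\langle u_p,\zeta u_r\rangle$ is skew in $p$ and $r$. Therefore $s\in\mathsf F^2(\varpi_a,\varpi_a)$.

Finally, let $u_p=e_p$ and $w_r=\exp(z\xi)e_r$. The matrix $\exp(z\xi)$ is lower unitriangular, so $\ell(u_{\hat p})=\delta_{pa}$ and $\ell(w_{\hat r})=\delta_{ra}$. Thus $s=\langle e_a,\exp(z\xi)e_a\rangle=-\frac12z^2q_a(\xi)+O(z^3)$.
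\end{proof}

\section{Degeneration of $X\times X$}\label{deg}

In this section, we give a criterion for a leading form of one pair of weights to be a leading form of another pair. The argument does not depend on the type of $G$.

\subsection{Covers}
For a finite tuple $\mathbf p$ of polynomials, let $|\mathbf p|$ denote the pointwise Euclidean norm.

\begin{definition}\label{cover}
A cover consists of finitely many non-zero tuples $\mathbf p_j$ of elements of $P_{d_j}(\alpha_j,\beta_j)$, together with rational numbers $c_j>0$, such that

i) $\sum_jc_jd_j=N$;

ii) for every $0<\tau<1$, the function $\prod_j|\mathbf p_j|^{-2\tau c_j}$ is integrable near the origin of $T_oX$.

\noindent Its cost is the pair of rational weights $\big(\sum c_j\alpha_j,\ \sum c_j\beta_j\big)$.
\end{definition}

The function in ii) is homogeneous, so it is then integrable on every bounded set. The model to keep in mind is the product of all the coordinates $\xi_{ba}$, $(b,a)\in\Gamma$.

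\subsection{Lifting}
For $0\leq t\leq1$, we put
\begin{equation*}
\lambda_t=(1-t)\lambda+t\mu,\qquad \mu_t=t\lambda+(1-t)\mu .
\end{equation*}
We use the Kawamata-Viehweg theorem \cite[\S 9.1]{La04} in the following form. On a smooth projective variety $Y$, let an integral divisor be numerically equivalent to $K_Y+A+C$. Here $A$ is a nef and big $\mathbb Q$-divisor, and $C$ has simple normal crossing support and coefficients in $[0,1)$. Then the divisor has no higher cohomology. We also use the equivalence between the klt property and local integrability \cite[\S 9.3]{La04}.

\begin{theorem}\label{lift}
Let $\lambda,\mu,\lambda',\mu'$ be dominant weights with $\lambda+\mu=\lambda'+\mu'$. Suppose there are a rational $t\in[0,1]$ and a cover of cost $(\alpha,\beta)$ such that
\begin{equation}\label{room}
\lambda'-\lambda_t+2\rho-\alpha\quad\text{and}\quad\mu'-\mu_t+2\rho-\beta
\end{equation}
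are strictly dominant. Then $\gr^d(\lambda,\mu)\subset\gr^d(\lambda',\mu')$ for all $d$. In particular, $V_\lambda\otimes V_\mu\leq V_{\lambda'}\otimes V_{\mu'}$.
\end{theorem}

\begin{proof}
Let $\pi:\widetilde Z\to Z$ be the blow-up of $\Delta$, with exceptional divisor $E$. Then $E$ is the bundle of lines in $TX$, and $K_{\widetilde Z}=\pi^*K_Z+(N-1)E$. Write $H(\lambda,\mu)$ for the class of $\pi^*(L_\lambda\boxtimes L_\mu)$, extended linearly to rational weights. The sections of $H(\lambda,\mu)-dE$ form the space $\mathsf F^d(\lambda,\mu)$, and restricting such a section to $E$ gives its leading form.

\textit{Step 1.} We first turn the cover into a divisor. For a small rational $\varepsilon>0$, multiply all the $c_j$ by $1-\varepsilon$. Then add one more tuple, a basis of $P_1(\rho,\rho)$, with coefficient $\varepsilon N$. We keep the notation $c_j,\alpha,\beta$ for the new data. We still have $\sum c_jd_j=N$, and the weights \eqref{room} remain strictly dominant. By Lemma \ref{forms} i), the new tuple vanishes only at the origin. So $\prod|\mathbf p_j|^{-2c_j}$ is locally integrable away from the origin. By homogeneity and Fubini's theorem, it is locally integrable on each affine chart of the projective space $\mathbb P(T_oX)$.

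Let $\mathfrak b_j\subset\mathcal O_E$ be the restriction of the base ideal of $|H(\alpha_j,\beta_j)-d_jE|$. On the fiber $\mathbb P(T_oX)$ it contains the entries of $\mathbf p_j$. So $\prod\mathfrak b_j^{c_j}$ is klt on this fiber. The ideals $\mathfrak b_j$ are $G$-stable. Over the open cell of $X$, the action of the opposite unipotent group therefore identifies $E$ and these ideals with the product of the cell and the fiber. The translates of the cell cover $X$, so $(E,\prod\mathfrak b_j^{c_j})$ is klt.

Choose an integer $k>\max c_j$. Let $D$ be the sum over $j$ of $c_j/k$ times the sum of $k$ general members of $|H(\alpha_j,\beta_j)-d_jE|$. Apply Bertini's theorem on a log resolution of the $\mathfrak b_j$. We obtain an effective $\mathbb Q$-divisor with
\begin{equation*}
D\equiv H(\alpha,\beta)-NE,\qquad E\not\subset\operatorname{Supp}D,\qquad (E,D|_E)\text{ klt}.
\end{equation*}

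\textit{Step 2.} Let $\sigma\neq0$ be the leading form of $s\in\mathsf F^d(\lambda,\mu)$. Let $S\in|H(\lambda,\mu)-dE|$ and $S'\in|H(\mu,\lambda)-dE|$ be the divisors of $s$ and $s'$. Neither contains $E$, and $S|_E=S'|_E=\operatorname{div}\sigma$ by Lemma \ref{swap}. Put
\begin{equation*}
\Theta=(1-t)S+tS'+D,\qquad M=H(\lambda',\mu')-dE .
\end{equation*}
Then $\Theta|_E=\operatorname{div}\sigma+D|_E$. Since $\lambda'+\mu'=\lambda+\mu$, we can regard $\sigma$ as a section of $M|_E$. In
\begin{equation*}
A=M-(K_{\widetilde Z}+E+\Theta)\equiv H(\lambda'-\lambda_t+2\rho-\alpha,\ \mu'-\mu_t+2\rho-\beta),
\end{equation*}
the multiples of $E$ have cancelled, as $-d-(N-1)-1+d+N=0$. Hence $A$ is the pull-back of an ample class on $Z$, and so it is nef and big.

\textit{Step 3.} Let $f:Y\to\widetilde Z$ be a log resolution of $(\widetilde Z,E+\Theta)$, and let $E'$ be the strict transform of $E$. Write
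\begin{equation*}
K_Y+E'=f^*(K_{\widetilde Z}+E+\Theta)+R,
\end{equation*}
where $R$ does not contain $E'$. Set $M'=f^*M+\lceil R\rceil$. Then
\begin{equation*}
M'-E'\equiv K_Y+f^*A+(\lceil R\rceil-R),
\end{equation*}
so $H^1(Y,M'-E')=0$. Thus every section of $M'|_{E'}$ extends to $Y$.

By adjunction, $R|_{E'}=R_0-f^*\operatorname{div}\sigma$, where $K_{E'}=f^*(K_E+D|_E)+R_0$. The klt property says that $\lceil R_0\rceil\geq0$. Rounding commutes with restriction to $E'$ because of the normal crossings. Therefore
\begin{equation*}
f^*\operatorname{div}\sigma+\lceil R\rceil|_{E'}=\lceil R_0\rceil\geq0,
\end{equation*}
and $f^*\sigma$ is a section of $M'|_{E'}$. Extend it to $Y$. The result is a rational section of $f^*M$ with poles only along the positive part of $\lceil R\rceil$. This part is $f$-exceptional, because $\Theta$ is effective. So the extension descends to a section of $M$ on $\widetilde Z$ whose restriction to $E$ is $\sigma$. This shows $\sigma\in\gr^d(\lambda',\mu')$.

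The last statement follows from Lemma \ref{swap} i) by taking duals.
\end{proof}

\section{Log-concavity for $Sp_{2n}$}\label{Sp}

In this section, we use a weight on the entries of $\xi$ to degenerate a product of minors to the product of all the coordinates.

\subsection{Minors for the half array}
Divide $\Gamma$ into the antidiagonals $\Gamma_k=\{(b,a)\in\Gamma:a+b=k\}$ for $3\leq k\leq2n+1$. Their sizes $1,1,2,2,\dots,n-1,n-1,n$ are those of the rows, below the top one, of the half Gelfand-Tsetlin array in \cite[\S 5]{Ki10}. Let $\delta_k$ be the minor with antidiagonal $\Gamma_k$:
\begin{align*}
\delta_{2i+1}&=[i+1,\dots,2i:1,\dots,i]&&(1\leq i\leq n),\\
\delta_{2i+2}&=[i+2,\dots,2i+1:1,\dots,i]&&(1\leq i\leq n-1).
\end{align*}

\begin{example}
For $Sp_6$, we can display $\Gamma$ by writing $k$ in the positions of $\Gamma_k$. The rows shown are $2,\dots,6$ and the columns are $1,2,3$:
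\begin{equation*}
\begin{array}{ccc}3&&\\4&5&\\5&6&7\\6&7&\\7&&\end{array}
\end{equation*}
The minors are $[2:1]$, $[3:1]$, $[34:12]$, $[45:12]$ and $[456:123]$.
\end{example}

\begin{proposition}\label{coverC}
For any rational numbers $u_2,\dots,u_n$ and $u_2',\dots,u_n'$ in $(0,1)$, there is a cover whose cost $(\alpha,\beta)$ satisfies
\begin{equation*}
2\rho-\alpha=(1,u_2,\dots,u_n),\qquad2\rho-\beta=(1,u_2',\dots,u_n').
\end{equation*}
\end{proposition}

\begin{proof}
Define the weight $wt(\xi_{ba})=(a+b-2n-1)^2$. It is compatible with the relations $\xi_{ba}=\pm\xi_{\bar a\bar b}$. In each term of the determinant $\delta_k$, the average of $a+b$ over the factors is $k$. By strict convexity, the antidiagonal term is the only one of least weight. So the part of least weight of $\delta=\prod_k\delta_k$ is $\pm\prod_\Gamma\xi_{ba}$. In particular, $\deg\delta=N$.

Substitute $z^{wt(\xi_{ba})}\xi_{ba}$ for $\xi_{ba}$ and divide by the lowest power of $z$. We get a polynomial family whose member at $z=0$ is this monomial. For $z\neq0$, its members are multiples of $\delta$ in rescaled coordinates. The log canonical threshold at the origin is lower semicontinuous in such a family \cite{DK01}, and it equals $1$ for the monomial. Hence $|\delta|^{-2\tau}$ is integrable near the origin for all $0<\tau<1$.

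By Lemma \ref{forms} ii), $\delta_{2i+1}\in P_i(\varpi_i,\varpi_i)$. We use it with coefficient $1$. The minor $\delta_{2i+2}$ belongs to $P_i(\varpi_j,\varpi_{j'})$ for all four choices of $j,j'\in\{i,i+1\}$. We use it four times, with the coefficients obtained by multiplying $u_{i+1}$ or $1-u_{i+1}$ (for $j=i$ or $j=i+1$) by $u'_{i+1}$ or $1-u'_{i+1}$ (for $j'=i$ or $j'=i+1$). These coefficients add up to $1$, so we have a cover. Since $\rho=\varpi_1+\dots+\varpi_n$,
\begin{equation*}
2\rho-\alpha=\rho-\sum_{i=1}^{n-1}\big(\varpi_i+(1-u_{i+1})\epsilon_{i+1}\big)=(1,u_2,\dots,u_n).
\end{equation*}
The computation for $\beta$ is the same.
\end{proof}

\subsection{Representations}

\begin{theorem}\label{thmC}
Let $\lambda,\mu,\lambda',\mu'$ be dominant weights of $Sp_{2n}$ with $\lambda+\mu=\lambda'+\mu'$. Suppose that, for some $t\in[0,1]$, every coordinate of $\lambda'-\lambda_t$ has absolute value less than $1/2$. Then $\gr^d(\lambda,\mu)\subset\gr^d(\lambda',\mu')$ for all $d$, and
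\begin{equation*}
V_\lambda\otimes V_\mu\leq V_{\lambda'}\otimes V_{\mu'}.
\end{equation*}
In particular, \eqref{ok} holds for $Sp_{2n}$.
\end{theorem}

\begin{proof}
We may assume that $t$ is rational. Write $\lambda'-\lambda_t=(v_1,\dots,v_n)$, so that $\mu'-\mu_t=-(v_1,\dots,v_n)$. Choose rational numbers $\frac12>w_2>\dots>w_n>\max_i|v_i|$. Then $u_i=w_i-v_i$ and $u'_i=w_i+v_i$ lie in $(0,1)$. For the cover of Proposition \ref{coverC}, the weights \eqref{room} are $(1\pm v_1,w_2,\dots,w_n)$. They are strictly decreasing and positive, hence strictly dominant. Now apply Theorem \ref{lift}.
\end{proof}

\begin{corollary}
If $\lambda^1,\dots,\lambda^r$ and $\nu$ are dominant weights of $Sp_{2n}$ with $\sum_j\lambda^j=r\nu$, then $V_{\lambda^1}\otimes\dots\otimes V_{\lambda^r}\leq V_\nu^{\otimes r}$.
\end{corollary}

\begin{proof}
Suppose that two of the weights, $\lambda$ and $\mu$, differ by at least $2$ in some coordinate. For $t$ slightly less than $1/2$, no coordinate of $\lambda_t$ lies in $\frac12+\mathbb Z$. Round $\lambda_t$ and $\mu_t$ to the nearest integral vectors $\lambda'$ and $\mu'$. These are dominant, have sum $\lambda+\mu$, and differ by at most $1$ in each coordinate. Replacing $(\lambda,\mu)$ by $(\lambda',\mu')$ can only enlarge the tensor product, by Theorem \ref{thmC}. It also strictly lowers $\sum_j|\lambda^j|^2$, so the process ends. At that point, the $r$ values of each coordinate differ by at most $1$ and have an integral mean. Hence all the weights equal $\nu$.
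\end{proof}

\section{Log-concavity for $Spin_m$}\label{SO}

For the orthogonal groups, the minors give a cover of cost exactly $(2\rho,2\rho)$, and this leaves no room in \eqref{room}. In this section, we lower the cost by trading a small part of each minor for the quadrics $q_a$.

\subsection{Factorization of the minors}
For $1\leq a\leq l$, let $x_a=(\xi_{ba})_{a<b<\bar a}\in\CC^{m-2a}$ be the $a$-th column of the half array. These vectors are independent coordinates on $T_oX$, and $q_a=\langle x_a,x_a\rangle$. Put $\kappa_i=2$ for $1\leq i\leq l$, except that $\kappa_l=1$ when $m$ is odd. Then
\begin{equation}\label{kappa}
\sum_{i\geq a}\kappa_i=m-2a,\qquad\sum_ii\kappa_i=N,\qquad\sum_i\kappa_i\varpi_i=2\rho .
\end{equation}

For $a\leq i\leq l$, let $M_{a,i}$ be the submatrix of $\xi$ with columns $a,\dots,i$ and rows $i+1,\dots,\bar a$. It depends only on $x_a,\dots,x_l$. Let $\mathbf m_{a,i}$ be the tuple of its maximal minors, and set $|\mathbf m_{i+1,i}|=1$. In the space of the vector $x_a$, consider the subspace
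\begin{equation*}
S_{a,i}=\langle e_{a+1},\dots,e_i\rangle+(\text{the column span of }M_{a+1,i}),\qquad S_{a,a}=0 .
\end{equation*}
It depends only on $x_{a+1},\dots,x_l$, and $S_{a,i}\subset S_{a,i+1}$. Let $h_{a,i}$ be the Hermitian distance from $x_a$ to $S_{a,i}$. Thus
\begin{equation}\label{order}
|x_a|=h_{a,a}\geq h_{a,a+1}\geq\dots\geq h_{a,l}.
\end{equation}

\begin{lemma}\label{factor}
We have $|\mathbf m_{a,i}|\geq h_{a,i}\,|\mathbf m_{a+1,i}|$. Almost everywhere, $\dim S_{a,i}=2(i-a)$ for all $a\leq i$.
\end{lemma}

\begin{proof}
Deleting the last row of $M_{a,i}$ can only lower the norm of its maximal minors. What remains is $M_{a+1,i}$ with one more column, formed by the entries of $x_a$ in the rows after $i$. The norm of the maximal minors is the volume spanned by the columns, that is, the base $|\mathbf m_{a+1,i}|$ times the height $h_{a,i}$.

We have $\dim S_{a,i}\leq2(i-a)<m-2a$, so all the $h_{a,i}$ are positive almost everywhere. There the matrices $M_{a+1,i}$ have full column rank by the first statement, and the dimensions are as claimed.
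\end{proof}

The quadrics will enter through the functions $\omega_a=|q_a|/|x_a|^2$.

\begin{lemma}\label{integral}
Let $\theta_1,\dots,\theta_l\geq0$ with $\sum\theta_a\leq1/2$, and let $0<\tau<1$. Then
\begin{equation*}
\prod_{a\leq i}h_{a,i}^{-2\tau\kappa_i}\ \prod_a\omega_a^{-2\tau\theta_a}
\end{equation*}
is integrable on the set where $|x_a|\leq1$ for all $a$.
\end{lemma}

\begin{proof}
We integrate over $x_1,x_2,\dots$ in this order. We claim that for $a<l$ and $0\leq\theta\leq\tau/2$,
\begin{equation}\label{step}
\int_{|x_a|\leq1}\omega_a^{-2\theta}\prod_{i\geq a}h_{a,i}^{-2\tau\kappa_i}\,dx_a\ \leq\ C\,\omega_{a+1}^{-2\theta}
\end{equation}
for almost all $x_{a+1},\dots,x_l$, with $C$ independent of these variables.

Let $S_{a,l+1}$ be the whole space. Write $x_a=y_a+\dots+y_l$, where $y_i$ lies in the Hermitian complement of $S_{a,i}$ in $S_{a,i+1}$. This complement has dimension $\kappa_i$ by Lemma \ref{factor}, and $h_{a,i}\geq|y_i|$.

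The plane $S_{a,a+1}$ has the orthonormal basis $e_{a+1}$, $x_{a+1}/|x_{a+1}|$. Let $(u,v)$ be the coordinates of $y_a$ in this basis. As a polynomial in $v$, the quadric $q_a$ has leading coefficient $q_{a+1}/|x_{a+1}|^2$. Hence
\begin{equation*}
|q_a|=\omega_{a+1}\,|v-r_1|\,|v-r_2|,
\end{equation*}
where $r_1$ and $r_2$ do not depend on $v$. Since $\kappa_a=2$ and $|x_a|\geq|u|,|v|$,
\begin{align*}
\omega_a^{-2\theta}h_{a,a}^{-4\tau}&=|x_a|^{-4\tau+4\theta}|q_a|^{-2\theta}\\
&\leq\omega_{a+1}^{-2\theta}\,|u|^{-2\tau}\,|v|^{-2(\tau-2\theta)}|v-r_1|^{-2\theta}|v-r_2|^{-2\theta}.
\end{align*}
By the weighted inequality of means, the product of the last three factors is at most $|v|^{-2\tau}+|v-r_1|^{-2\tau}+|v-r_2|^{-2\tau}$. Its integral over $|v|\leq1$ is bounded independently of $r_1$ and $r_2$. The remaining factors $|u|^{-2\tau}$ and $|y_i|^{-2\tau\kappa_i}$ for $i>a$ are integrable on the unit balls of $\CC$ and $\CC^{\kappa_i}$. This proves \eqref{step}.

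Apply \eqref{step} for $a=1,\dots,l-1$ with $\theta=\tau(\theta_1+\dots+\theta_a)$. We are left with the integral of $|x_l|^{-2\tau\kappa_l}\omega_l^{-2\theta}$ for some $\theta\leq\tau/2$. If $m$ is odd, then $x_l\in\CC$ and $\omega_l=1$, so it is finite. If $m$ is even, then $x_l=(u,v)$ and $q_l=2uv$. The integrand is then at most $|2uv|^{-2\tau}$, which is integrable as well.
\end{proof}

\begin{proposition}\label{coverBD}
For $Spin_m$ there is a cover of cost $(\alpha,\alpha)$ with $2\rho-\alpha$ strictly dominant.
\end{proposition}

\begin{proof}
Put $\eta_i=3^{-i}$ and $\theta_a=\frac12\sum_{i=a}^l\eta_i$. Then $\theta_a<\frac34\eta_a$, and so $\sum\theta_a<1/2$. By Lemma \ref{forms}, the entries of $\mathbf m_{1,i}$ lie in $P_i(\varpi_i,\varpi_i)$, and $q_a\in P_2(\varpi_a,\varpi_a)$. We take $\mathbf m_{1,i}$ with coefficient $\kappa_i-\eta_i$, and $q_a$ with coefficient $\theta_a$. By \eqref{kappa}, the total degree is
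\begin{equation*}
\sum_ii(\kappa_i-\eta_i)+\sum_a\sum_{i\geq a}\eta_i=N .
\end{equation*}
Lemma \ref{factor} gives $|\mathbf m_{1,i}|\geq\prod_{a\leq i}h_{a,i}$. From \eqref{order} we obtain
\begin{equation*}
|q_a|^{\theta_a}=\omega_a^{\theta_a}\prod_{i\geq a}h_{a,a}^{\eta_i}\ \geq\ \omega_a^{\theta_a}\prod_{i\geq a}h_{a,i}^{\eta_i}.
\end{equation*}
Multiplying these inequalities, we find
\begin{equation*}
\prod_i|\mathbf m_{1,i}|^{\kappa_i-\eta_i}\prod_a|q_a|^{\theta_a}\ \geq\ \prod_{a\leq i}h_{a,i}^{\kappa_i}\prod_a\omega_a^{\theta_a}.
\end{equation*}
So condition ii) of Definition \ref{cover} follows from Lemma \ref{integral}.

The cost is $(\alpha,\alpha)$, where
\begin{equation*}
2\rho-\alpha=\sum_{a=1}^l(\eta_a-\theta_a)\varpi_a .
\end{equation*}
All the coefficients are positive. For $a<l$, the $\varpi_a$ are the first $l-1$ fundamental weights. The weight $\varpi_l$ is twice the spin weight if $m$ is odd, and the sum of the two half-spin weights if $m$ is even. Hence $2\rho-\alpha$ is strictly dominant.
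\end{proof}

\subsection{Representations}

\begin{theorem}\label{thmBD}
Let $\lambda,\mu,\lambda',\mu'$ be dominant weights of $Spin_m$ such that $\lambda+\mu=\lambda'+\mu'$ and $\lambda'$ lies on the segment from $\lambda$ to $\mu$. Then $\gr^d(\lambda,\mu)\subset\gr^d(\lambda',\mu')$ for all $d$, and
\begin{equation*}
V_\lambda\otimes V_\mu\leq V_{\lambda'}\otimes V_{\mu'}.
\end{equation*}
In particular, \eqref{ok} holds for $Spin_m$ and for $SO_m$.
\end{theorem}

\begin{proof}
We have $\lambda'=\lambda_t$ and $\mu'=\mu_t$ for a rational $t\in[0,1]$. For the cover of Proposition \ref{coverBD}, both weights in \eqref{room} equal $2\rho-\alpha$. So Theorem \ref{lift} applies.
\end{proof}

\medskip

We close with what is not proved here. We do not treat the exceptional groups. For them, Theorem \ref{lift} reduces \eqref{ok} to finding one cover of cost $(\alpha,\beta)$ with $2\rho-\alpha$ and $2\rho-\beta$ strictly dominant, a problem that does not involve $\lambda$ or $\mu$. Also, the conjecture of \cite{CFS14} allows more pairs $(\lambda',\mu')$ than Theorems \ref{thmC} and \ref{thmBD} do, and we make no claim about the remaining pairs.

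\end{document}
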